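\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cO}{\mathcal O}
\newcommand{\OO}{\mathrm O}
\newcommand{\UU}{\mathrm U}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\ind}{ind}
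\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title{Projective Dimension and Cohomology\\ of the Real Oscillator Representation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $(G,G')$ be a reductive dual pair in a real metaplectic group. Write
$K,K'$ for maximal compact subgroups, $\fg=\fk\oplus\fp$ for the complexified
Cartan decomposition, and $\omega$ for the Fock model of the oscillator
representation. If $\pi$ is an irreducible $(\fg,K)$-module, then
$\Hom_{\fg,K}(\omega,\pi)$ is the dual of a $(\fg',K')$-module $\Theta(\pi)$.
Howe \cite{howe} proved that $\Theta(\pi)$ has finite length and, when it is not
zero, a unique irreducible quotient.

Adams, Prasad and Savin \cite{aps} proposed to study $\Theta(\pi)$ together with
the groups $\Ext^i(\omega,\pi)$, and obtained formulas for their alternating sum
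over a $p$-adic field. They asked whether $\omega$ is projective as a
representation of $G$, or at least has no higher $\Ext$ with irreducible
representations, when the split rank of $G$ is at most that of $G'$. They raised
this question for $(\fg,K)$-modules as well \cite[Question 6.3]{aps}.

In the $p$-adic case there is a generic vanishing theorem \cite{chenzou}. For
$(\GL(m),\GL(n))$ projectivity holds exactly when $n\ge 2m-1$ \cite{clltz}, and
the higher $\Ext$ groups are known for characters \cite{clltz} and for ladder
representations \cite{droschl}. Over $\R$, Lang \cite{lang} gave sufficient
conditions for projectivity for certain pairs, and Geng and Xue \cite{gengxue}
proved that the smooth versions of these groups have finite length.

Our first result answers the question for all real dual pairs, and determines
exactly which degrees occur. The space $\omega$ is a polynomial ring $\C[W]$. An
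element of $\fp$ acts on it as the sum of a quadratic polynomial and a second
order differential operator. The quadratic polynomials are the components of a
moment map $\mu:W\to\fp^*$. Put
\[
\delta=\dim\fp-\codim\mu^{-1}(0).
\]
Thus $\delta=0$ if and only if $\mu$ is flat.

\begin{theorem}\label{t:pd}
For every real reductive dual pair, the projective dimension of $\omega$ as a
$(\fg,K)$-module is $\delta$. There is an irreducible $\pi$ with
$\Ext^i_{\fg,K}(\omega,\pi)\ne0$ if and only if $0\le i\le\delta$.
\end{theorem}

See Section \ref{s:pd}. To list the values of $\delta$, put $a_+=\max(a,0)$, let
$\binom a2=0$ for $a\le1$, and set
\begin{gather*}
\delta_{\GL}(a,b;k)=\max_{0\le i\le k}\,(a-i)_+(b-k+i)_+,\\
\delta_{\OO}(m;k)=\binom{m+1-\lceil k/2\rceil}2,\qquad
\delta_{\Sp}(m;k)=\binom{m-k}2.
\end{gather*}
For the irreducible pairs we obtain the following table, in which $p,q,m\ge1$.
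\[
\begin{array}{llll}
G&G'&\delta&\omega\text{ is projective iff}\\ \hline
\GL(m,\R)&\GL(n,\R)&\delta_{\OO}(m;n)&n\ge2m-1\\
\GL(m,\C)&\GL(n,\C)&\delta_{\GL}(m,m;n)&n\ge2m-1\\
\GL(m,\HH)&\GL(n,\HH)&\delta_{\Sp}(2m;n)&n\ge2m-1\\
\OO(p,q)&\Sp(2n,\R)&\delta_{\GL}(p,q;n)&n\ge p+q-1\\
\Sp(2m,\R)&\OO(r,s)&\delta_{\OO}(m;r)+\delta_{\OO}(m;s)&r,s\ge2m-1\\
\UU(p,q)&\UU(r,s)&\delta_{\GL}(p,q;r)+\delta_{\GL}(p,q;s)&r,s\ge p+q-1\\
\Sp(p,q)&\OO^*(2n)&\delta_{\GL}(2p,2q;n)&n\ge2p+2q-1\\
\OO^*(2m)&\Sp(r,s)&\delta_{\Sp}(m;r)+\delta_{\Sp}(m;s)&r,s\ge m-1\\
\OO(m,\C)&\Sp(2n,\C)&\delta_{\Sp}(m;n)&n\ge m-1\\
\Sp(2m,\C)&\OO(n,\C)&\delta_{\OO}(2m;n)&n\ge4m-1
\end{array}
\]
So the two forms of the question are equivalent, and the answer is affirmative
exactly in the stable range and one step beyond it. Outside this range the real
case differs sharply from the $p$-adic one, where $\Ext^i$ vanishes above the
split rank of $G$. For $(\GL(n,\C),\GL(n,\C))$ we have
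$\delta=\lfloor n^2/4\rfloor$, and for $(\OO(p,1),\Sp(2n,\R))$ we have
$\delta=(p-n)_+$.

The upper bound in Theorem \ref{t:pd} is a filtration argument, of the kind used
in the stable range by Loke and Ma \cite{lokema}. The main point is the lower
bound, since passing to an associated graded module can increase projective
dimension. We regard a resolution of $\omega$ as a complex of differential
operators. This lets us exchange the Iwasawa subalgebra of $\fg$ for an abelian
Lie algebra without changing the relevant $\Ext$ groups.

Next we compute the higher groups in a basic case. Put
\[
\Theta_i(\pi)=H_i(\fg,K;\omega\otimes\pi^\vee).
\]
This is a $(\fg',K')$-module with dual $\Ext^i_{\fg,K}(\omega,\pi)$, and
$\Theta_0=\Theta$. Consider the pair $(\OO(p,q),\Sp(2n,\R))$ with $p,q\ge1$. The
group $G$ has four characters $\chi=\chi_{\epsilon,\eta}$ which are trivial on its
identity component. Here $\epsilon,\eta\in\{0,1\}$, and $\chi$ restricts to
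$\det^\epsilon\boxtimes\det^\eta$ on $K=\OO(p)\times\OO(q)$. By Poincar\'e duality
\[
H^j(\fg,\fk;\omega)\simeq\bigoplus_\chi\Theta_{pq-j}(\chi).
\]
The left side is the space of classes from which one builds cohomological theta
series, such as those of Kudla and Millson \cite{km}. Bergeron, Millson and
Ralston \cite{bmr} took up the problem of computing it, and solved it for $q=1$.
We treat all $p,q,n$. By Theorem \ref{t:pd} we may assume $n<p+q$.

Write the highest weight of a $K'$-type as $\tau+\frac{p-q}2(1,\dots,1)$, where
$\tau_1\ge\dots\ge\tau_n$ are integers. Put $c_j=j-\tau_j$ and
\[
p_\tau=p-\#\{j:c_j\le p\},\qquad q_\tau=q-\#\{j:c_j>n-q\}.
\]
Call $\tau$ \emph{$\chi$-admissible} if
\begin{itemize}
\item[(a)] $\tau_j$ is congruent modulo $2$ to $\epsilon$, $\epsilon+\eta$ or $\eta$,
according as $c_j\le n-q$, $n-q<c_j\le p$ or $p<c_j$;
\item[(b)] $p_\tau\ge\eta$, $q_\tau\ge\epsilon$, and both $\epsilon(p_\tau-\eta)$ and
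$\eta(q_\tau-\epsilon)$ are even.
\end{itemize}
For a partition $\kappa$ write $\ell(\kappa)$ for the number of its rows.

\begin{theorem}\label{t:types}
Suppose $n<p+q$. Only $\chi$-admissible $K'$-types occur in $\Theta_i(\chi)$. For
such a $\tau$,
\[
\sum_i[\Theta_i(\chi):\tau]\,t^i
=t^{\epsilon p_\tau+\eta q_\tau-\epsilon\eta}\sum_\kappa t^{4|\kappa|},
\]
where $\kappa$ runs over the partitions with $2\ell(\kappa)\le p_\tau-\eta$ and
$2\kappa_1\le q_\tau-\epsilon$. Every irreducible subquotient of any
$\Theta_i(\chi)$ is multiplicity free under $K'$, and two of them with a common
$K'$-type are isomorphic. So the same formula gives the Jordan-H\"older
multiplicities.
\end{theorem}

The right side is the Poincar\'e polynomial of the $\chi$-part of the homology of
the compact dual symmetric space of $\OO(p_\tau,q_\tau)$.

For the trivial character we determine the modules themselves. The module
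$R=\Theta_0(1)$ embeds in a degenerate principal series representation of $G'$, by
the theorem of Rallis in the form proved over $\R$ in \cite{kr}. Let
$R_\kappa\subset R$ be the sum of the $K'$-types with $p_\tau\ge2\ell(\kappa)$ and
$q_\tau\ge2\kappa_1$. The ring $H^*(\fg,K)$ has a basis of Schubert classes
$\sigma_\kappa$, of degree $4|\kappa|$. The next result extends Rallis's theorem to
all degrees.

\begin{theorem}\label{t:rallis}
Suppose $n<p+q$. Then $\Theta_i(1)=0$ unless $4\mid i$. Each $R_\kappa$ is a
submodule of $R$, and the cap products with the $\sigma_\kappa$ give an isomorphism
of $(\fg',K')$-modules
\[
\Theta_{4k}(1)\simeq\bigoplus_{|\kappa|=k}R_\kappa .
\]
\end{theorem}

See Section \ref{s:orth}. For $p+q>2n$ the results extend to the coefficient
systems of Funke and Millson \cite{fm}; see Proposition \ref{p:coeff}. We do not
determine the extensions between composition factors for the three nontrivial
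characters, and we do not give a formula for $\Theta_i(\pi)$ for general $\pi$.

\section{Some background}

For $(\fg,K)$-modules and their homology see \cite{kv} and \cite{wallach}. If $E$
is a locally finite representation of $K$, then $P(E)=U(\fg)\otimes_{U(\fk)}E$ is
projective, and every projective $(\fg,K)$-module is a summand of some $P(E)$. Let
$\fs$ be the complexified Lie algebra of the subgroup $AN$ in an Iwasawa
decomposition of $G$. Since $\fg=\fs\oplus\fk$, the module $P(E)$ is free over
$U(\fs)$. Writing $\pd$ for projective dimension, we therefore have
\begin{equation}\label{e:iwasawa}
\pd_{U(\fs)}L\le\pd_{\fg,K}L
\end{equation}
for every $(\fg,K)$-module $L$.

Let $\mathcal Z=U(\fg)^G$. By theorems of Harish-Chandra, each $K$-isotypic
subspace of a finitely generated $(\fg,K)$-module is finitely generated over
$\mathcal Z$, and such a module has finite length if a maximal ideal of
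$\mathcal Z$ kills it.

\begin{lemma}\label{l:detect}
Let $L\neq0$ be a finitely generated $(\fg,K)$-module, and suppose
$0\le i\le\pd_{\fg,K}L$. Then $\Ext^i_{\fg,K}(L,\pi)\ne0$ for some irreducible $\pi$.
\end{lemma}

\begin{proof}
Resolve $L$ by modules $P(E)$ with $E$ finite dimensional. This shows that
$\Ext^i(L,Y)$ is finitely generated over $\mathcal Z$ if $Y$ is finitely generated.
It is nonzero if $Y$ is the $i$-th syzygy. Choose a maximal ideal $\fz$ in its
support, and let $T$ be the functor $\Ext^i(L,-)$ localized at $\fz$. Since $Y$ is
Noetherian, we may replace it by a quotient so that $T(Y)\ne0$ but $T$ vanishes
on all proper quotients of $Y$.

Suppose $z\in\fz$ and $zY\ne0$. Then $T(Y/zY)=0$, so $T(zY)\to T(Y)$ is onto. As
$zY\simeq Y/\ker z$, this forces $\ker z=0$. Then $z$ acts surjectively on $T(Y)$,
contrary to Nakayama's lemma. Hence $\fz Y=0$, so $Y$ has finite length, and $T$
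is nonzero on one of its composition factors.
\end{proof}

We recall the structure of the Fock model from \cite{remarks} and
\cite[\S3]{howe}. To the groups $G$ in the table attach Hermitian groups $M\supset G$:
\[
\begin{array}{lll}
\GL(m,\R)\subset\Sp(2m,\R),&\GL(m,\C)\subset\UU(m,m),&\GL(m,\HH)\subset\OO^*(4m),\\
\OO(p,q)\subset\UU(p,q),&\Sp(p,q)\subset\UU(2p,2q),&\OO(m,\C)\subset\OO^*(2m),\\
\Sp(2m,\C)\subset\Sp(4m,\R).
\end{array}
\]
In the three remaining cases take $M=G\times G$, with opposite complex structures
on the factors. Up to covers, $M$ is the centralizer of $K'$ in the symplectic
group, with one proviso: if $r$ or $s$ is zero, the corresponding factor of $M$
acts trivially. For a reducible pair take products.

There is a $K$-stable decomposition $\fm=\fm^+\oplus\fm^0\oplus\fm^-$, and the
three summands change degrees in $\omega$ by $2,0,-2$. We have $\fk\subset\fm^0$
and $\fp\subset\fm^+\oplus\fm^-$, and the projection $\fp\to\fm^+$ is an
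isomorphism. So with $\fq=\fm^0\oplus\fm^-$,
\begin{equation}\label{e:complements}
\fm=\fm^+\oplus\fq=\fs\oplus\fq .
\end{equation}
The abelian algebra $\fm^+\simeq\fp$ acts by multiplication by the components of
$\mu$, and these generate $\C[W]^{K'}$. Put $S=U(\fm^+)$, a polynomial ring. Then
each $K'$-isotypic subspace $\omega_\tau$ is a finitely generated $S$-module.

\section{Change of complement}

In this section $\fm$ is any finite dimensional complex Lie algebra and $\fq$ is a
subalgebra. For a finite dimensional $\fq$-module $F$ put
$N(F)=U(\fm)\otimes_{U(\fq)}F$. By a \emph{complement} we mean a subalgebra $\fa$
with $\fm=\fa\oplus\fq$. As $\fa$-modules, $N(F)=U(\fa)\otimes F$ and
$N(\C)=U(\fa)$.

The next proposition is an elementary form of the principle that duality commutes
with non-characteristic restriction; compare \cite{chemla}.

\begin{proposition}\label{p:complement}
Let $N_\bullet$ be a complex of $\fm$-modules with terms $N(F_i)$. Up to
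isomorphism, the complex of vector spaces $\Hom_{\fa}(N_\bullet,U(\fa))$ does not
depend on the complement $\fa$.
\end{proposition}

\begin{proof}
The coproduct of $U(\fm)$ gives a map $N(F)\to N(\C)\otimes N(F)$. Its transpose
makes $\cO=N(\C)^*$ a commutative algebra and $N(F)^*$ an $\cO$-module. These
structures involve no complement.

A complement $\fa$ identifies $\cO$ with $U(\fa)^*$, the ring of formal power
series at the identity of a Lie group with Lie algebra $\fa$. It identifies
$N(F)^*$ with the free module $\cO\otimes F^*$. An $\fa$-linear map
$N(F)\to N(F')$ is a matrix of right multiplications by elements of $U(\fa)$, so
its transpose is a matrix of invariant differential operators. In particular, the
transposes of the differentials of $N_\bullet$ are differential operators between
$\cO$-modules.

Let $\Diff(\cO,N(F)^*)$ be the space of differential operators of finite order.
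It is a right $\cO$-module, where a function acts by being multiplied into the
argument. Using the residue field $\C$ of $\cO$, put
\[
D^i=\Diff(\cO,N(F_i)^*)\otimes_{\cO}\C .
\]
Composition on the left with the transposed differentials makes $D^\bullet$ a
complex. Its definition involves no complement.

Transposition is a map of complexes $\Hom_\fa(N_\bullet,N(\C))\to D^\bullet$. A
basis of $\fa$ gives invariant vector fields which form an $\cO$-basis of all
vector fields. By considering symbols, we see that the ordered monomials in these
fields form a basis of $\Diff(\cO,\cO)$ as a right $\cO$-module. So the map is an
isomorphism in each degree.
\end{proof}

\section{Projective dimension}\label{s:pd}

Return to the algebra $\fm$ attached to a dual pair. By a \emph{lowest weight
module} we mean a graded $(\fm,K)$-module which is finitely generated over $S$.
Here $\fm^+,\fm^0,\fm^-$ have degrees $2,0,-2$, and $K$ preserves degrees.

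\begin{proposition}\label{p:lowest}
A lowest weight module $L$ is finitely generated over $U(\fg)$, and
$\pd_{\fg,K}L=\pd_SL$.
\end{proposition}

\begin{proof}
Let $F$ be the sum of the graded pieces of $L$ of degree at most $k$. It is finite
dimensional and stable under $\fq$ and $K$. For large $k$ the map $N(F)\to L$ is
onto, and its kernel is again a lowest weight module. Repeating this gives a
resolution $N_\bullet\to L$ with terms $N(F_i)$, which may be infinite. Since
$\fg/\fk\simeq\fm/\fq$, we have $N(F_i)\simeq P(F_i)$ as $(\fg,K)$-modules. This
gives the first assertion.

Assume $L\neq0$ and put $d=\pd_SL$. The $d$-th syzygy $\Omega$ of $N_\bullet$ is a
graded projective $S$-module. So $\Omega=S\otimes E$ for a graded $K$-stable
subspace $E$. Filter $\Omega$ by degree. On the associated graded space $\fp$ acts
through its projection to $\fm^+$. Hence $P(E)\to\Omega$ is an isomorphism, and
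$\pd_{\fg,K}L\le d$.

By \eqref{e:complements} both $\fs$ and $\fm^+$ are complements to $\fq$, and
$N_\bullet$ is a free resolution over each of them. Proposition \ref{p:complement}
gives
\[
\Ext^i_{U(\fs)}(L,U(\fs))\simeq\Ext^i_S(L,S)\qquad(i\ge0).
\]
The right side is nonzero for $i=d$. Now \eqref{e:iwasawa} gives
$\pd_{\fg,K}L\ge d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:pd}]
We have $\omega=\bigoplus_\tau\omega_\tau$, and each $\omega_\tau$ is a lowest weight
module. So $\pd_{\fg,K}\omega=\max_\tau\pd_S\omega_\tau$. This is the largest $i$
with $\Tor^S_i(\omega,\C)\ne0$. These $\Tor$ groups are the Koszul homology of the
polynomial ring $\C[W]$ with respect to the $\dim\fp$ components of $\mu$. By
\cite[Theorem 1.6.17]{bh} the largest such $i$ is
$\dim\fp-\codim\mu^{-1}(0)=\delta$. For the last assertion apply Lemma
\ref{l:detect} to a summand $\omega_\tau$ of projective dimension $\delta$.
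\end{proof}

We now verify the table. The map $\mu$ is a product, over the classical factors of
$K'$, of maps of the following three kinds.

For a factor $\UU(k)$, the map is $(x,y)\mapsto xy^t$, from
$M_{a\times k}\times M_{b\times k}$ to $M_{a\times b}$. The part of the zero fiber
on which $x$ has rank $i\le\min(a,k)$ has codimension $(a-i)(k-i)+bi$. Subtracting
this from $ab$ gives $(a-i)(b-k+i)$, and the maximum is $\delta_{\GL}(a,b;k)$.

For a factor $\OO(k)$, the map sends $x\in M_{m\times k}$ to its Gram matrix in
$\mathrm{Sym}^2\C^m$. On the zero fiber the rows of $x$ lie in an isotropic subspace
of dimension $i=\min(m,\lfloor k/2\rfloor)$, and generically they span it. So the
fiber has dimension $mi+i(k-i)-\binom{i+1}2$, which gives $\delta_{\OO}(m;k)$.

For a compact factor $\Sp(k)$, the map sends $x\in M_{m\times2k}$ to its Gram matrix
in $\bigwedge^2\C^m$. In the same way, with $i=\min(m,k)$, the zero fiber has
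dimension $mi+i(2k-i)-\binom i2$, which gives $\delta_{\Sp}(m;k)$.

We also record the finiteness statement which is needed below.

\begin{corollary}
If $\pi$ has finite length, then $\Theta_i(\pi)$ has finite length, and it is zero
for $i>\delta$.
\end{corollary}

\begin{proof}
The resolution of $\omega_\tau$ by the modules $P(F_i)$ shows that $\Theta_i(\pi)$
is admissible. The algebras $U(\fg)^G$ and $U(\fg')^{G'}$ have the same image in
$\mathrm{End}(\omega)$ \cite{przebinda}. So by Wigner's lemma an ideal of finite
codimension in $U(\fg')^{G'}$ kills $\Theta_i(\pi)$.
\end{proof}

\section{Orthogonal-symplectic dual pairs}\label{s:orth}

Let $G=\OO(p,q)$, let $G'$ be the metaplectic cover of $\Sp(2n,\R)$, and put
$N=p+q$. We assume $n<N$. For the sake of induction we allow $p$, $q$ or $n$ to be
zero.

The Fock model is $\C[x,y]$, where $x$ is a $p\times n$ matrix and $y$ is a
$q\times n$ matrix. The group $K$ acts on the rows in the natural way. The spaces
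$\fp$ and $\fp'^+$ are spanned by the operators
\[
Z_{\alpha\beta}=\sum_j\bigl(x_{\alpha j}y_{\beta j}
-\partial_{x_{\alpha j}}\partial_{y_{\beta j}}\bigr),\qquad
X_{jk}=\sum_\alpha x_{\alpha j}x_{\alpha k}
-\sum_\beta\partial_{y_{\beta j}}\partial_{y_{\beta k}}.
\]
Exchanging $x$ with $y$, and $p$ with $q$, exchanges $\fp'^+$ with $\fp'^-$. We refer
to this as \emph{symmetry}. As in the Introduction we omit the shift
$\frac{p-q}2$ from weights, so $x_{\alpha j}$ has weight $e_j$ and $y_{\beta j}$ has
weight $-e_j$.

The module $\Theta_*(\chi)$ is the homology of the complex
$(\bigwedge^\bullet\fp\otimes\omega\otimes\chi)^K$, whose differential contracts
with a basis vector of $\fp^*$ and applies the corresponding $Z_{\alpha\beta}$. Filter the $i$-th term by
polynomial degree plus $2i$. This gives a convergent spectral sequence, as in
\cite{bmr}:
\begin{equation}\label{e:ss}
(\Tor^S_i(\omega,\C)\otimes\chi)^K\ \Longrightarrow\ \Theta_i(\chi).
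\end{equation}

\subsection{$\Tor^S_i(\omega,\C)$}

These groups are representations of $\GL(p)\times\GL(q)\times\GL(n)$. They were
computed by Enright \cite{enright} and by Sam, Snowden and Weyman
\cite[\S5]{ssw}. We state the answer in terms of words.

Let $J=\{n-q+1,\dots,p\}$. A \emph{$\tau$-word} is a labeling of $J$, read from
left to right, by the letters $A,B,C$. We require that the letters $C$ occupy the
places $c_j$ which lie in $J$, and that $A$ occurs $q_\tau$ times and $B$ occurs
$p_\tau$ times. Since $p_\tau+q_\tau+\#\{j:c_j\in J\}=|J|$, such words exist if and
only if $p_\tau,q_\tau\ge0$.

For $u\in J$, let $a(u)$ be the number of letters $A$ to the right of $u$, and
$b(u)$ the number of letters $B$ to the left of $u$. Define partitions $\lambda$ and
$\nu$, with $p$ and $q$ parts (zeros included), as follows.
\begin{itemize}
\item The parts of $\lambda$ are the $\tau_j$ with $c_j\le n-q$, and the $a(u)$ with
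$u$ labeled $B$ or $C$.
\item The parts of $\nu$ are the $-\tau_j$ with $c_j>p$, and the $b(u)$ with $u$
labeled $A$ or $C$.
\end{itemize}
The \emph{degree} of the word is the number of pairs consisting of a $B$ and an $A$
to its right. Counting places gives
\begin{equation}\label{e:ab}
\tau_j=a(c_j)-b(c_j)\qquad(c_j\in J).
\end{equation}

\begin{proposition}[\cite{enright}, \cite{ssw}]\label{p:tor}
The multiplicity space of $\tau$ in $\Tor_i^S(\omega,\C)$ is the direct sum of the
Schur modules $\mathbf S_\lambda\C^p\boxtimes\mathbf S_\nu\C^q$, over the
$\tau$-words of degree $i$.
\end{proposition}

The rule in \cite{ssw} is phrased with the transposed partitions
$\lambda^\dagger,\nu^\dagger$. To compare, label all the $c_j$ by $C$, the remaining
integers to the left of $J$ by $A$, and those to the right by $B$. Then the letters
$A$ sit at the places $\lambda_k^\dagger-k+1$ and the letters $B$ at the places
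$n-\nu_k^\dagger+k$, for $k\ge1$. The degree is the length of the permutation which
sorts these two sequences. Note also that the summand indexed by $(\lambda,\nu)$ has
filtration degree $|\lambda|+|\nu|$.

\subsection{$\Theta_i(\chi)$}

The character $\det^\epsilon$ of $\OO(p)$ occurs in $\mathbf S_\lambda\C^p$ if and
only if all $p$ parts of $\lambda$ are congruent to $\epsilon$ modulo $2$, and then
it occurs once. So the multiplicity of $\tau$ on the left side of \eqref{e:ss} is
zero unless condition (a) holds for those $c_j$ outside $J$. In that case it is the
number of $\tau$-words of degree $i$ such that, modulo $2$,
\begin{equation}\label{e:parity}
a(u)\equiv\epsilon\ \text{ at each $B$ and $C$},\qquad
b(u)\equiv\eta\ \text{ at each $A$ and $C$}.
\end{equation}
The degree is the sum of $a(u)$ over the letters $B$. So for such a word it is
congruent to $\epsilon p_\tau$. The differentials of the spectral sequence commute
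with $K'$ and lower $i$ by one. This proves:

\begin{lemma}\label{l:degenerate}
The spectral sequence \eqref{e:ss} degenerates.
\end{lemma}

It remains to count the words satisfying \eqref{e:parity}. By \eqref{e:ab} there are
none unless (a) holds for all $j$, so assume this. If $p_\tau=q_\tau=0$, the only word
is a nonempty string of $C$'s. It satisfies \eqref{e:parity} exactly when
$\epsilon=\eta=0$, in agreement with (b).

Otherwise the conditions at the letters $C$ follow from the others. Indeed, a
maximal string of $C$'s is adjacent to a $B$, with which it shares the value of $a$,
or to an $A$, with which it shares the value of $b$. By \eqref{e:ab} and (a), either
congruence at a letter $C$ implies the other. So we may delete the letters $C$.

If $\epsilon=1$ the remaining word must end in $A$, and the condition at this letter
is $p_\tau\equiv\eta$. If $\eta=1$ it must begin with $B$, and the condition there is
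$q_\tau\equiv\epsilon$. These requirements amount to (b). Delete these letters too.
This lowers the degree by $\epsilon p_\tau+\eta q_\tau-\epsilon\eta$, and leaves a
word with $p_\tau-\eta$ letters $B$ and $q_\tau-\epsilon$ letters $A$, subject to
\eqref{e:parity} with $\epsilon=\eta=0$.

A word with these numbers of letters is the same thing as a partition in a
$(p_\tau-\eta)\times(q_\tau-\epsilon)$ rectangle. The rows are the values of $a$ at
the letters $B$, and the columns are the values of $b$ at the letters $A$. The
conditions say that all rows and columns are even. So the partition is obtained from
some $\kappa$ by replacing each box with a $2\times2$ square. This proves the formula
in Theorem \ref{t:types}.

The rest of that theorem comes from the following lemma. In degree zero it is a
familiar see-saw argument; see \cite{ma}.

\begin{lemma}\label{l:scalar}
The algebra $U(\fg')^{K'}$ acts on the $\tau$-isotypic subspace of $\Theta_i(\chi)$
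by a character which depends only on $\tau$.
\end{lemma}

\begin{proof}
Here $\fm=\mathfrak{gl}(N)$. By \cite{remarks} the $K'$-invariants in the Weyl
algebra are the image of $U(\fm)$, and $\omega_\tau$ is a multiple of an irreducible
$\fm$-module. So an element of $U(\fg')^{K'}$ acts on $\omega$ by an element of
$U(\fm)^G$. The center $Z(\fm)$ of $U(\fm)$ maps onto the invariant differential
operators on $\GL(N)/\OO(N)$ \cite[II.5]{helgason}, that is,
\[
U(\fm)^G=Z(\fm)+(\fg\,U(\fm))^G .
\]
The first summand acts on $\omega_\tau$ by scalars. An element of the second acts by a
composition of $(\fg,K)$-maps $\omega\to\fg\otimes\omega\to\omega$, where the last
map is the action of $\fg$. This map induces zero on homology. For if $P_\bullet$ is a
projective resolution of $\omega\otimes\chi$, it lifts to the action map
$\fg\otimes P_\bullet\to P_\bullet$, which is zero on coinvariants.
\end{proof}

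In an irreducible $(\fg',K')$-module, a nonzero multiplicity space of a $K'$-type is
an irreducible $U(\fg')^{K'}$-module, and together with the $K'$-type it determines
the module \cite[\S3.5]{wallach}. So Lemma \ref{l:scalar} completes the proof of
Theorem \ref{t:types}.

\subsection{$\Theta_i(1)$}

We prove Theorem \ref{t:rallis}. Write $\Theta_i=\Theta_i(1)$. By Theorem
\ref{t:types} this is zero unless $4\mid i$, and $\Theta_{4k}$ has the same
$K'$-multiplicities as $\bigoplus_{|\kappa|=k}R_\kappa$.

The ring $H^*(\fg,K)=(\bigwedge\fp^*)^K$ is generated by the Pontryagin classes of the
tautological bundle of rank $p$ on the Grassmannian. Let $\sigma_\kappa$ be the Schur
polynomial obtained by taking these classes as the elementary symmetric functions. It
is zero unless $2\ell(\kappa)\le p$ and $2\kappa_1\le q$, and the remaining
$\sigma_\kappa$ form a basis. The classes $\sigma_\kappa$ are compatible with
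restriction to $\OO(p-1,q)$, and symmetry takes $\sigma_\kappa$ to
$\pm\sigma_{\kappa^\dagger}$. Cap product commutes with $(\fg',K')$. So we have a
homomorphism
\[
\rho:\Theta_{4k}\longrightarrow\bigoplus_{|\kappa|=k}R,\qquad
\rho(\xi)=(\sigma_\kappa\cap\xi)_\kappa .
\]
It is enough to show that $\rho$ is injective and that its $\kappa$-component has
image in $R_\kappa$.

We use two lemmas. Put $|\tau|=\sum_j|\tau_j|$. A nonzero polynomial of weight $\tau$
has degree at least $|\tau|$. Call a cycle of weight $\tau$ \emph{minimal} if it is
nonzero and has polynomial degree $|\tau|$.

\begin{lemma}\label{l:minimal}
\hfil
\begin{enumerate}
\item A minimal cycle is not a boundary.
\item Suppose $a(c_j)b(c_j)=0$ for all $c_j\in J$, in every $\tau$-word of degree $i$
satisfying \eqref{e:parity}. Then every highest weight vector of weight $\tau$ in
$\Theta_i$ is represented by a minimal cycle. The hypothesis always holds if $i=0$.
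\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{l:degenerate}, a boundary is the boundary of a chain in the same step
of the filtration. For a minimal cycle, this chain would have polynomial degree at most
$|\tau|-2$. This gives (1). In (2), equation \eqref{e:ab} shows that
$|\lambda|+|\nu|=|\tau|+2i$ for all the words in question. So the $\tau$-isotypic part
of $\Theta_i$ lies in this step of the filtration.
\end{proof}

Let $X=X_{11}$, and put $\Delta_a=\det(X_{jk})_{1\le j,k\le a}$, with $\Delta_0=1$.
Consider $\C[X]$-modules $Y$ which are graded by the weights of the center of $K'$,
compatibly with $X$, and put $\overline Y=Y/(X-1)Y$. Since $X$ has nonzero degree,
$X-1$ is injective on $Y$. So $Y\mapsto\overline Y$ is exact. Moreover $\overline Y=0$
if and only if $X$ is locally nilpotent on $Y$.

\begin{lemma}\label{l:special}
Suppose $p,n\ge1$, and let $\Theta_i^1$ be the analogue of $\Theta_i$ for the pair
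$(\OO(p-1,q),\Sp(2n-2,\R))$. There are isomorphisms
\[
\overline{\Theta_i}\simeq\Theta^1_i\otimes\C[t_2,\dots,t_n]
\]
under which $\sigma_\kappa$ acts as $\sigma_\kappa\otimes1$, and $\Delta_a$ acts as
$\Delta_{a-1}\otimes1$ for $a\ge1$.
\end{lemma}

\begin{proof}
Write $\omega=\omega_1\otimes\omega_{n-1}$, separating the first columns of $x$ and $y$
from the others. Identify $\omega_1$ with a space of distributions in the variable
$(x,w)\in\R^{p,q}$, by sending $f(x,y)$ to $f(x,-\partial_w)\delta_0(w)$. Then $(\fg,K)$
acts geometrically, and $X$ is multiplication by $|x|^2-|w|^2$.

The hyperboloid $X=1$ is $G/G_1$, where $G_1=\OO(p-1,q)$ is the stabilizer of the first
basis vector $e$. It meets the subspace $w=0$ transversally in the sphere $K/K_1$.
Filtering by degree in $y$, we see that restriction identifies $\overline{\omega_1}$
with the space of $K$-finite distributions on $G/G_1$ supported on $K/K_1$. This space
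is $\ind(\C)$, where $\ind$ is the left adjoint of restriction from $(\fg,K)$ to
$(\fg_1,K_1)$ \cite[Chapters I, II]{kv}. By the Mackey isomorphism
\cite[Theorem 2.103]{kv},
\[
\overline\omega=\ind(\C)\otimes\omega_{n-1}\simeq\ind(\omega_{n-1}).
\]
The functor $\ind$ preserves projectives, and it is exact because
$\fg_1\cap\fk=\fk_1$. Since $X-1$ is injective on $\omega$ and on its homology, we get
\[
\overline{\Theta_i}\simeq H_i(\fg,K;\overline\omega)\simeq H_i(\fg_1,K_1;\omega_{n-1}).
\]
The second isomorphism is Shapiro's lemma, under which $H^*(\fg,K)$ acts by restriction
to $(\fg_1,K_1)$.

As a $(\fg_1,K_1)$-module, $\omega_{n-1}$ is the tensor product of the Fock model of
the smaller pair with the trivial module $\C[t_2,\dots,t_n]$, where $t_j=x_{1j}$. Each
$X_{jk}$ is an invariant operator-valued polynomial in $(x,w)$, so it is induced from
its value at $e$. For $j,k\ge2$ these values are $X_{11}=1$, $X_{1k}=t_k$ and
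$X_{jk}=X^1_{jk}+t_jt_k$, where $X^1_{jk}$ belongs to the smaller pair. The assertion
about $\Delta_a$ follows.
\end{proof}

\begin{proposition}\label{p:injective}
The map $\rho$ is injective.
\end{proposition}

\begin{proof}
We use induction on $n$. If $n=0$ this is the duality between homology and
cohomology, and if $pq=0$ only $\Theta_0$ is nonzero. Otherwise let $Y$ be the kernel
of $\rho$. By Lemma \ref{l:special} and induction, $\overline Y=0$. So $X$ is locally
nilpotent on $Y$. The $K'$-conjugates of $X$ span the abelian algebra $\fp'^+$, which is
therefore locally nilpotent on $Y$. By symmetry so is $\fp'^-$. Hence every vector of
$Y$ generates a finite dimensional submodule.

Suppose $Y\ne0$. The infinitesimal character of $\Theta_i$ is
$(\frac N2-1,\dots,\frac N2-n)$ \cite{przebinda}. It must be regular and integral, so
$N$ is even and $N\ge2n+2$. Then $Y$ contains a highest weight vector $\xi$ for $\fg'$.
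It satisfies $X\xi=0$, and in our normalization its weight is $\tau=(m,\dots,m)$ with
$m=q-n-1$.

For this $\tau$ we have $c_j=n-q+1+j$. So every $\tau$-word consists of one letter,
followed by $n$ letters $C$, followed by letters $A$ and $B$. If \eqref{e:parity} holds,
the first letter is $A$. Then $b(c_j)=0$ for all $j$, and $m\ge0$ by \eqref{e:ab}. By
Lemma \ref{l:minimal}(2), $\xi$ is represented by a minimal cycle $z$. The cycle $Xz$
has weight $\tau+2e_1$, and its leading term $(\sum_\alpha x_{\alpha1}^2)z$ is nonzero
of degree $|\tau|+2=|\tau+2e_1|$. So $Xz$ is minimal, and $X\xi\ne0$ by Lemma
\ref{l:minimal}(1). This is a contradiction.
\end{proof}

\begin{proposition}\label{p:image}
The submodule $Y=\sigma_\kappa\cap\Theta_{4|\kappa|}$ of $R$ is contained in $R_\kappa$.
\end{proposition}

\begin{proof}
We first claim that $\Delta_a$ is locally nilpotent on $Y$, provided
$0\le a\le\min(p,n)$ and $p-a<2\ell(\kappa)$. If $a=0$ then $\sigma_\kappa=0$. If
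$a\ge1$, then by Lemma \ref{l:special} and induction on $a$, the operator $\Delta_a$ is
locally nilpotent on $\overline Y$. Hence $X$ is locally nilpotent on
$Y[\Delta_a^{-1}]$. The subgroup of $K'$ lying over $\UU(a)$ acts on this localization,
and the conjugates of $X$ under this subgroup span the $X_{jk}$ with $j,k\le a$. So
$\Delta_a$ is locally nilpotent on $Y[\Delta_a^{-1}]$, which is therefore zero. This
proves the claim.

Now suppose $Y$ contains a $K'$-type $\tau$ with $p_\tau<2\ell(\kappa)$. Put
$a=p-p_\tau$. Then $c_j\le p$ exactly when $j\le a$, and the claim applies to $a$. We
use the transition coefficients of the degenerate principal series containing $R$
\cite{kr}, \cite{leezhu}. They show that if $\tau+2e_j$ is dominant, then $\fp'^+$
maps the $K'$-type $\tau$ nontrivially to $\tau+2e_j$, unless $c_j=p+1$. Raising
$\tau_1,\dots,\tau_a$ in turn, we may assume these entries are positive.

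By Lemma \ref{l:minimal}(2), the highest weight vector of type $\tau$ is represented by
a minimal polynomial $f$. The leading term of $\Delta_a^kf$ is $f$ times the $k$-th
power of the leading $a\times a$ minor of $x^tx$. This is nonzero because $a\le p$.
Its weight is $\tau+2k(e_1+\dots+e_a)$, so $\Delta_a^kf$ is minimal. By Lemma
\ref{l:minimal}(1) it is nonzero in $R$ for all $k$, contrary to the claim. Hence
$p_\tau\ge2\ell(\kappa)$ for all $K'$-types of $Y$. By symmetry $q_\tau\ge2\kappa_1$.
\end{proof}

Propositions \ref{p:injective} and \ref{p:image}, together with the equality of
$K'$-multiplicities, prove Theorem \ref{t:rallis}.

\subsection{$\Theta_i(F_\lambda\otimes\chi)$}

Assume $N>2n$. For a partition $\lambda$ with at most $N/2$ rows, let $F_\lambda$ be the
corresponding irreducible representation of $\OO(N,\C)$. Put
$\xi_j=\lambda_j+\frac N2-j$ and $\xi(\lambda)=(\xi_1,\dots,\xi_n)$, so that
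$\xi_1>\dots>\xi_n>0$. By the correspondence of infinitesimal characters
\cite{przebinda}, the module $\Theta_i(F_\lambda\otimes\chi)$ is zero if
$\ell(\lambda)>n$, and otherwise it has infinitesimal character $\xi(\lambda)$.

\begin{proposition}\label{p:coeff}
If $\ell(\lambda)\le n$, then $\Theta_i(F_\lambda\otimes\chi)$ is the image of
$\Theta_i(\chi)$ under the translation equivalence from infinitesimal character $\xi(0)$
to $\xi(\lambda)$.
\end{proposition}

\begin{proof}
It suffices to pass from $\lambda$ to a partition $\lambda'=\lambda+e_j$ with $j\le n$.
Let $V,V'$ be the standard representations of $G,G'$. The action of $V\otimes V'$ on
$\omega$ through the Weyl algebra gives equivariant maps
\[
\phi:V\otimes\omega\to V'\otimes\omega,\qquad\psi:V'\otimes\omega\to V\otimes\omega .
\]
Let $\mathcal C$ be the Casimir element of $\fg$, normalized to act on $F_\lambda$ by
$\sum_k\lambda_k(\lambda_k+N-2k)$. After scaling $\psi$, the canonical commutation
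relations give
\[
\psi\phi=n+\tfrac12(\mathcal C_{V\otimes\omega}-\mathcal C_V-\mathcal C_\omega).
\]
Similarly $\phi\psi$ is a nonconstant affine function of
$\mathcal C'_{V'\otimes\omega}-\mathcal C'_\omega$, where $\mathcal C'$ is the Casimir
element of $\fg'$.

Tensor with $F_\lambda\otimes\chi$ and take homology. We obtain maps in both directions
between $\Theta_i(V\otimes F_\lambda\otimes\chi)$ and
$V'\otimes\Theta_i(F_\lambda\otimes\chi)$. The summand $F_{\lambda'}$ of
$V\otimes F_\lambda$ is the only one on which $\mathcal C$ exceeds its value on
$F_\lambda$ by $2\xi_j+1$. So by Wigner's lemma, $\Theta_i(F_{\lambda'}\otimes\chi)$ is
the generalized eigenspace of $\psi\phi$ with eigenvalue $n-\frac N2-\xi_j$. This number
is not zero. Hence $\phi$ identifies $\Theta_i(F_{\lambda'}\otimes\chi)$ with the
corresponding generalized eigenspace of $\phi\psi$.

The latter is a generalized eigenspace of $\mathcal C'$, for an eigenvalue depending only
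on $N,n,\lambda,j$. For compact $\OO(N)$ we have $\Theta_0(F_{\lambda'})\ne0$
\cite{remarks}, so this eigenvalue is the one given by $\xi(\lambda')$. Finally,
$\mathcal C'$ takes distinct values on the possible infinitesimal characters
$\xi(\lambda)\pm e_k$ of $V'\otimes\Theta_i(F_\lambda\otimes\chi)$. So the eigenspace is
the translate of $\Theta_i(F_\lambda\otimes\chi)$.
\end{proof}

\section{Examples}

Take $n=1$ and $p,q\ge1$. Then $p_\tau=p$ if $\tau\le-p$, and $p_\tau=p-1$ otherwise.
Similarly $q_\tau=q$ if $\tau\ge q$, and $q_\tau=q-1$ otherwise. So $R$ is a full
principal series representation. If $p$ and $q$ are odd, Theorem \ref{t:rallis} says
that $\Theta_i(1)\simeq R\otimes H_i(\fg,K)$.

If $p$ and $q$ are even, $R$ has two discrete series submodules $D^+$ and $D^-$, given by
$\tau\ge q$ and $\tau\le-p$. For $\kappa$ in the $\frac p2\times\frac q2$ rectangle,
\[
R_\kappa=
\begin{cases}
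R&2\ell(\kappa)<p,\ 2\kappa_1<q\\
D^+&2\ell(\kappa)<p,\ 2\kappa_1=q\\
D^-&2\ell(\kappa)=p,\ 2\kappa_1<q\\
0&2\ell(\kappa)=p,\ 2\kappa_1=q.
\end{cases}
\]

Now let $n=a+b$ with $0\le a<p$ and $0\le b<q$. Let $\tau$ have $a$ entries equal to
$q-b$, followed by $b$ entries equal to $a-p$. Then $p_\tau=p-a$ and $q_\tau=q-b$, and
$\tau$ is admissible for $(\epsilon,\eta)\equiv(q-b,p-a)$. The polynomial in Theorem
\ref{t:types} is then monic of degree $(p-a)(q-b)$. So $\tau$ occurs exactly once in the
corresponding summand of
\[
H^{aq+bp-ab}(\fg,\fk;\omega).
\]
For $b=0$ these are the degree $nq$ and the weight $\frac{p+q}2$ of the Kudla-Millson
class \cite{km}. Thus there is such a class for each of these signatures $(a,b)$, and its
degree is the codimension of the symmetric space of $\OO(p-a,q-b)$. By Theorem
\ref{t:pd}, the least of these degrees is the first one in which
$H^*(\fg,\fk;\omega)$ is nonzero.

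\end{document}
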